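\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{natbib}

\newtheorem{assumption}{Assumption}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Reg}{Reg}

\begin{document}

\title{\bf A Variational Bayesian Approach to Optimal Contextual Search with Corrupted Feedback}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This paper determines the minimax regret of contextual search under absolute (symmetric) loss when some of the feedback is false. With the hidden vector and the contexts in the Euclidean unit ball of $\R^d$ and $C$ false answers, the minimax regret is $\Theta(\sqrt d+C)$. It is attained by a deterministic polynomial-time algorithm that knows neither $C$ nor the number of rounds $T$. This improves the bounds $O(d\log d)$ for truthful feedback and $O(C+d\log T)$ for corrupted feedback. For an arbitrary norm the regret is $O(d+C)$, which is optimal for the cube. If each answer is false with probability at most $1/2-\gamma$, the minimax expected regret in the Euclidean ball is $\Theta(\sqrt d/\gamma^2)$. The algorithm fits normal approximations to a check-loss quasi-posterior at several resolutions and requires them to share one mean. Each guess comes from a single convex program.
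\end{abstract}

\section{Introduction}

Contextual search is binary search with covariates. A vector $\theta\in\R^d$ is hidden. In round $t$ an adversary presents a context $u_t$, the learner guesses the value $\ip{u_t}{\theta}$, and the learner is told only whether the guess was high or low. The regret is the sum of the absolute errors. The problem arose in feature-based pricing \citep{cohen20}. The method of \cite{lobel18} has regret $O(d\log(dT))$ over $T$ rounds. \cite{paesleme18} showed that the regret need not grow with $T$, and \cite{liu21} reduced it to $O(d\log d)$.\footnote{The latter bound is often compared with a lower bound of order $d$. That lower bound holds when $\theta$ ranges over the cube $[-1,1]^d$. In the Euclidean unit ball the same construction gives $\sqrt d$. Both cases are treated here.}

These methods discard every vector that contradicts an answer, so one false answer can eliminate $\theta$. \cite{krishnamurthy21} introduced the model with $C$ adversarial corruptions and obtained regret of order $(C+1)d^3$ up to logarithmic factors in $T$. \cite{paesleme22} replaced the set of candidates with a density and obtained $O(C+d\log T)$. For answers flipped at random, \cite{liu21} gave a bound polynomial in $d$ and free of $T$. To the author's knowledge these are the best published bounds. They leave open the correct dependence on $d$, and whether an additive cost for corruption is compatible with regret that stays bounded as $T$ grows.

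This paper settles both questions. The minimax regret is $\Theta(\sqrt d+C)$, and it is attained deterministically in polynomial time. A false answer is in fact charged only for the error made in its own round, with a factor that can be brought arbitrarily close to the optimal value 2. The same algorithm has optimal regret under random noise.

The method is Bayesian in the loose sense that a loss function takes the place of a negative log-likelihood \citep{yu01,chernozhukov03}. The loss is a tilted absolute value, as in quantile regression \citep{koenker78}. Its linear growth limits the influence of a false answer. The quasi-posterior is approximated by a normal distribution at each of a sequence of resolutions, and the approximations are tied together through their mean. For any context, a coarse approximation keeps the mean from moving far, and the next finer one gains enough to pay for the movement.

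Several ingredients have precedents. Variational approximations of quasi-posteriors were studied by \cite{alquier16}, and their online use by \cite{cherief19}. Convexity of normal variational objectives in a square root of the covariance was used by \cite{challis13}. The first-order condition below is a decomposition of the identity of the kind introduced by \cite{john48} and \cite{lewis78}. One potential per resolution, with the relevant resolution selected by a width, appears in \cite{liu21}. Running many scales at once to get regret bounds in terms of the instantaneous regrets is the idea behind MetaGrad \citep{vanerven16}.\footnote{Horizon-free bounds, including ones based on treating all scales at once, have also been announced in 2026 preprints on the neighboring problem of online inverse linear optimization. No result from that literature is used here.} The contribution of this paper is the coupled objective in Section \ref{sec:obj} and the proof that its minimum is almost monotone over time.

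\section{Multiple-resolution variational learning}

This section presents the method for a general sequence of linear losses. The setting is given first, followed by the objective (Section \ref{sec:obj}) and the regret bound (Section \ref{sec:bound}). The prior and the weights are then explained (Section \ref{sec:prior}). Contextual search is recovered in Section \ref{sec:app}. Appendix \ref{app:review} lists the standard results used in the proofs.

Let $|\cdot|$ be the Euclidean norm and $\mathcal P$ the set of symmetric positive definite $d\times d$ matrices. In round $t=1,2,\dots$ the learner selects $x_t\in\Theta$ and then observes $g_t\in\R^d$. The first assumption describes the parameter space.

\begin{assumption}\label{ass:set}
The set $\Theta$ is a nonempty compact convex subset of the Euclidean unit ball.
\end{assumption}

The second assumption bounds the observations.

\begin{assumption}\label{ass:grad}
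$|g_t|\le1$ for every $t$.
\end{assumption}

No probability model is imposed. The vector $g_t$ may depend in any way on $x_1,\dots,x_t$.

\subsection{The objective}\label{sec:obj}

Define the smoothed absolute value
\begin{equation}\label{eq:psi}
\psi(m,r)=
\begin{cases}
|m| & \text{if } r\le |m|,\\[2pt]
\dfrac{m^2+r^2}{2r} & \text{if } r>|m|,
\end{cases}
\qquad (m,r)\in\R^2 .
\end{equation}
For $r\ge0$ it equals $E|m+rU|$ with $U$ uniform on $[-1,1]$. For $x\in\R^d$ and $S\in\mathcal P$, the Kullback--Leibler divergence of $N(x,S^2)$ from the prior $N(0,I/d)$ is
\begin{equation}\label{eq:kl}
D(x,S)=\frac d2\left(|x|^2+\tr S^2\right)-\log\det(\sqrt d\,S)-\frac d2\ \ge0 .
\end{equation}

Fix $\tau\in(0,1)$. For $j=0,1,2,\dots$ define a resolution, a weight and a temperature,
\begin{equation}\label{eq:par}
\epsilon_j=\frac{2^{-j}}{\sqrt d},\qquad
w_j=\frac{\tau}{(j+1)(j+2)},\qquad
\mu_j=\frac{192\,\epsilon_j}{w_j}.
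\end{equation}
The weights sum to $\tau$. After $n\ge0$ rounds, put $m_t(x)=\ip{g_t}{x-x_t}$ for $t\le n$ and
\begin{equation}\label{eq:G}
G_{nj}(x,S)=w_j\sum_{t=1}^n\psi\big(m_t(x),\,|Sg_t|-\epsilon_j\big)+\mu_jD(x,S).
\end{equation}
This is a variational free energy with two modifications. The normal marginal in direction $g_t$ is replaced by a uniform one, and spread below $\epsilon_j$ is not charged. With $J_n=\lceil2\log_2(n+1)\rceil$, the full objective is
\begin{equation}\label{eq:L}
L_n(x,S_0,\dots,S_{J_n})=\sum_{t=1}^nm_t(x)+\sum_{j=0}^{J_n}G_{nj}(x,S_j),
\qquad x\in\Theta,\ S_j\in\mathcal P .
\end{equation}
It is jointly convex and attains its minimum, denoted $\Psi_n$ (see Appendix \ref{app:main}).

\medskip\noindent\textbf{Algorithm.} In round $n+1$, find a feasible point at which
\begin{equation}\label{eq:acc}
L_n\le\Psi_n+\tfrac12(n+1)^{-4},
\end{equation}
and let $x_{n+1}$ be its first component.

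\subsection{The regret bound}\label{sec:bound}

All upper bounds in the paper follow from one inequality. Throughout, $c_0=11000$. No attempt is made to optimize this constant.

\begin{theorem}\label{thm:main}
Suppose Assumptions \ref{ass:set} and \ref{ass:grad} hold. For every $T$ and every $\theta\in\Theta$, the algorithm satisfies
\[
\sum_{t=1}^T\ip{g_t}{x_t-\theta}\ \le\ \tau\sum_{t=1}^T\big|\ip{g_t}{x_t-\theta}\big|+\frac{c_0\sqrt d}{\tau}.
\]
\end{theorem}

Appendix \ref{app:main} contains the proof, which bounds $\Psi_T$ from both sides. The upper bound comes from evaluating $L_T$ at $x=\theta$ and $S_j=\epsilon_jI$. The lower bound comes from showing that $\Psi_n$ can decrease only by a summable amount.

To see why, let $S_j$ be the current optimal matrices and let $g$ be the new observation. Take the first $j$ with $|S_jg|\ge2\epsilon_j$. Resolution $j-1$ is narrow in direction $g$, so it resists movement of the mean. As a result the new linear term can lower the minimum by at most $w_j\epsilon_j/4$. Resolution $j$ is wide in direction $g$. It must either stay wide and pay for the new term in (\ref{eq:G}), or shrink and move far from its optimum. Either choice costs at least $w_j\epsilon_j/4$.

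\subsection{Choice of prior and weights}\label{sec:prior}

The prior variance $1/d$ makes the cost of moving the mean across the unit ball comparable to the cost of halving the spread in every direction. Both contribute order $d$ to (\ref{eq:kl}). Reaching resolution $j$ therefore costs order $\mu_jd(j+1)$. The largest temperatures are of order $1/(\tau\sqrt d)$, so these costs add up to order $\sqrt d/\tau$.

The weights must be summable so that an observation is charged at most $\tau|m_t(\theta)|$ over all resolutions together. They must also decay more slowly than $\epsilon_j$, so that the temperatures remain summable. The choice (\ref{eq:par}) meets both requirements.

\section{Computation}\label{sec:comp}

The program (\ref{eq:L}) has $O(d^2\log(n+2))$ variables and requires no integration or sampling. Operations below are arithmetic operations, square roots and logarithms.

\begin{proposition}\label{prop:time}
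Suppose Assumptions \ref{ass:set} and \ref{ass:grad} hold, and $\Theta$ has a separation oracle and contains a ball of radius $r_0$. Then a point satisfying (\ref{eq:acc}) can be found deterministically with a number of operations and oracle calls polynomial in $d$, $n$, $\log(1/\tau)$ and $\log(1/r_0)$.
\end{proposition}

The proof is at the end of Appendix \ref{app:main}.

\section{Application to contextual search}\label{sec:app}

Let $\theta$ belong to a known convex body $\Theta$ inside the Euclidean ball of radius $R$ about the origin. In round $t$ the learner sees a context with $|u_t|\le1$, guesses $y_t$ and receives an answer $a_t\in\{-1,+1\}$. The answer is \emph{truthful} if $a_t(y_t-\ip{u_t}{\theta})\ge0$ and \emph{false} otherwise. Contexts and answers may be chosen adaptively, and the answer may depend on the current guess. Define
\[
e_t=|y_t-\ip{u_t}{\theta}|,\qquad
\Reg_T=\sum_{t\le T}e_t,\qquad
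\Lambda_T=\sum_{t\le T:\ a_t\text{ false}}e_t .
\]

The learner runs the algorithm on $\Theta/R$, guesses $y_t=R\ip{u_t}{x_t}$ and sets $g_t=a_tu_t$.

\subsection{Upper bounds}

\begin{theorem}\label{thm:upper}
The following statements hold for every $T$.

a) For any sequence of contexts and answers,
\[
\Reg_T\le\frac1{1-\tau}\left(2\Lambda_T+\frac{c_0R\sqrt d}{\tau}\right).
\]
In particular, if $R=1$, $\tau=1/2$ and at most $C$ answers are false, then
\[
\Reg_T\le 8C+4c_0\sqrt d .
\]

b) Let $\gamma\in(0,1/2]$. Suppose that each answer is false with conditional probability at most $1/2-\gamma$, given the past, the current context and the current guess. If $\tau=\gamma$, then $E[\Reg_T]\le c_0R\sqrt d/\gamma^2$.

c) Suppose instead that $\Theta$ is the unit ball of an arbitrary norm, the contexts lie in the dual unit ball, and at most $C$ answers are false. After a linear change of coordinates depending only on the norm, the algorithm with $\tau=1/2$ has $\Reg_T\le8C+4c_0d$.
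\end{theorem}

The proof is in Appendix \ref{app:upper}. Part a also covers corruption measured by magnitude, as in \cite{paesleme22}. Suppose the answer is truthful about $\ip{u_t}{\theta}+z_t$ for an arbitrary perturbation $z_t$. It can be false about $\ip{u_t}{\theta}$ only if $e_t\le|z_t|$. Hence $\Lambda_T\le\sum_t|z_t|$, and the regret is $O(R\sqrt d+\sum_t|z_t|)$.

\subsection{Lower bounds}

Elementary constructions show that each part of Theorem \ref{thm:upper} has the right order.

\begin{theorem}\label{thm:lower}
Consider any learner, possibly randomized. In parts a--c, $\Theta$ is the Euclidean unit ball.

a) For $T\ge\max(d,C)$, there are a $\theta$ and an adversary giving at most $C$ false answers with $E[\Reg_T]\ge\max(\sqrt d,C)$.

b) If $E[\Reg_T]\le AE[\Lambda_T]+B$ holds for all $T$, $\theta$ and adversaries, with constants $A,B\ge0$, then $A\ge2$.

c) If answers are flipped independently with probability $1/2-\gamma$ and $T\ge d\lceil1/(32\gamma^2)\rceil$, there are a $\theta$ and contexts with $E[\Reg_T]\ge\sqrt d/(64\gamma^2)$.

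d) If $\Theta=[-1,1]^d$ and the contexts are coordinate vectors, part a holds with $\max(d,C)$ as the lower bound.
\end{theorem}

The proof is in Appendix \ref{app:lower}.

\section{Conclusion}

The minimax regret of contextual search under absolute loss was shown to be $\Theta(\sqrt d+C)$ with $C$ false answers and $\Theta(\sqrt d/\gamma^2)$ with random noise. Both rates are attained in polynomial time by coupling variational approximations at several resolutions.

The algorithm stores the whole history, so its cost per round grows with the number of rounds. It would be useful to obtain the same guarantee with cost depending only on $d$. The bound for random noise requires a known lower bound on $\gamma$, and removing that requirement is another question for future work.

\appendix
\section*{Appendix}

\section{Review of standard results}\label{app:review}

\emph{Subgradients} \citep{hiriart01}. For finite convex functions on an open convex set, the subdifferential of a sum is the sum of the subdifferentials. A point minimizes such a function over a convex subset exactly when some subgradient has nonnegative inner product with every feasible displacement. The subgradients of the support function of a compact convex set are the maximizers in its definition. Suppose $\psi:\R^2\to\R$ is convex and nondecreasing in its second argument, $m$ is affine, and $r$ is convex and differentiable. Then $\psi(m,r)$ is convex, and its subgradients are $\alpha\nabla m+\omega\nabla r$ with $(\alpha,\omega)\in\partial\psi(m,r)$.

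\emph{The ellipsoid method} \citep[Section 2.2]{bubeck15}. Let $Q\subset\R^N$ be a convex body with a separation oracle. Suppose it contains a ball of radius $r_1$ and lies in a known ball of radius $r_2$. Let $f:Q\to[-F,F]$ be convex, with an oracle for values and subgradients. A point of $Q$ with value within $\eta$ of the minimum can be found with a number of operations and oracle calls polynomial in $N$ and $\log(Fr_2/(\eta r_1))$.

\emph{John's theorem} \citep{john48}. Every origin-symmetric convex body in $\R^d$ has a linear image that contains the Euclidean unit ball and lies in the concentric ball of radius $\sqrt d$.

\emph{Pinsker's inequality.} The total variation distance between two probability measures is at most $\sqrt{\mathrm{KL}/2}$, where $\mathrm{KL}$ is their Kullback--Leibler divergence.

\section{Proof of Theorem \ref{thm:main}}\label{app:main}

The first lemma collects the properties of $\psi$. Let
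\[
\mathcal D=\{(\alpha,\omega)\in\R^2:\ 0\le\omega\le(1-\alpha^2)/2\}.
\]

\begin{lemma}\label{lem:psi}
a) $\psi(m,r)=\max_{(\alpha,\omega)\in\mathcal D}(\alpha m+\omega r)$. In particular $\psi$ is convex and nondecreasing in $r$, and $\psi(m,r)\ge\max(|m|,r/2)$.

b) If $(\alpha,\omega)$ attains this maximum and $\omega>0$, then $r\ge0$ and $m=\alpha r$.

c) If $(\alpha,\omega)$ attains this maximum and $|\lambda|\le1/4$, then for all $(m',r')$, with $\Delta m=m'-m$ and $\Delta r=r'-r$,
\[
\psi(m',r')-\psi(m,r)-\alpha\Delta m\ \ge\ \omega\left[\Delta r+\lambda(\Delta m-\alpha\Delta r)-\frac{\lambda^2}{4}r'\right].
\]
\end{lemma}

\begin{proof}
If $r\le0$, the maximum is $|m|$. If $r>0$, a maximizer has $\omega=(1-\alpha^2)/2$, with $\alpha$ the point of $[-1,1]$ nearest to $m/r$. This gives (\ref{eq:psi}). The lower bounds come from the points $(\pm1,0)$ and $(0,1/2)$ of $\mathcal D$.

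Suppose a maximizer has $\omega>0$. Then $|\alpha|<1$. Also $r\ge0$, since otherwise replacing $\omega$ by 0 would increase the value. If $r>0$ then $\alpha=m/r$. If $r=0$ then $\alpha m=|m|$, which forces $m=0$. This proves b.

For c, put $\alpha'=\alpha+\lambda\omega$ and $\omega'=\omega(1-\lambda\alpha-\lambda^2/4)\ge0$. Since $\omega\le1/2$,
\[
\frac{1-\alpha'^2}{2}=\frac{1-\alpha^2}{2}-\lambda\alpha\omega-\frac{\lambda^2\omega^2}{2}\ge\omega'.
\]
Thus $(\alpha',\omega')\in\mathcal D$ and
\[
\psi(m',r')\ge\alpha m'+\omega r'+\lambda\omega(m'-\alpha r')-\frac{\lambda^2}{4}\omega r'.
\]
Subtract $\psi(m,r)=\alpha m+\omega r$ and use $\omega(m-\alpha r)=0$, which follows from b.
\end{proof}

Since $S\mapsto|Sg_t|$ and $D$ are convex, $L_n$ is convex. It is continuous, and all terms other than the divergences are bounded below. The divergence $D(x,S)$ tends to infinity when an eigenvalue of $S$ tends to $0$ or $\infty$. Hence $L_n$ has a minimizer, denoted $(x^*,S_0^*,\dots,S_{J_n}^*)$.

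Rounds with $g_t=0$ contribute nothing to $L_n$ and are omitted from the sums below. For the other rounds $S\mapsto|Sg_t|$ is differentiable on $\mathcal P$. By the optimality condition in Appendix \ref{app:review}, there are pairs
\[
(\alpha_{tj},\omega_{tj})\in\partial\psi\big(m_t(x^*),\,|S_j^*g_t|-\epsilon_j\big)
\]
for which the corresponding subgradient of $L_n$ vanishes in each $S_j$ and satisfies
\begin{equation}\label{eq:optx}
\Big\langle\sum_{t\le n}g_t+\sum_{j\le J_n}\xi_j,\ x-x^*\Big\rangle\ge0\quad\text{for all }x\in\Theta,
\end{equation}
where $\xi_j=w_j\sum_{t}\alpha_{tj}g_t+\mu_jd\,x^*$. Define the normalized gap at resolution $j$ by
\[
B_j(x,S)=\frac1{\mu_j}\Big[G_{nj}(x,S)-G_{nj}(x^*,S_j^*)-\ip{\xi_j}{x-x^*}\Big].
\]
By (\ref{eq:optx}), every feasible point satisfies
\begin{equation}\label{eq:gap}
L_n(x,S_0,\dots,S_{J_n})\ge\Psi_n+\sum_{j\le J_n}\mu_jB_j(x,S_j).
\end{equation}

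In the next two lemmas $j$ is fixed and is dropped from the notation. For each round $t$ set
\[
s_t=|S^*g_t|,\qquad v_t=\frac{S^*g_t}{s_t},\qquad \pi_t=\frac{w\,\omega_ts_t}{\mu}.
\]
Introduce $d$ further indices $k$, which represent the prior. For these, let the $v_k$ be an orthonormal basis of eigenvectors of $S^*$ with eigenvalues $\sigma_k$, and let $\pi_k=d\sigma_k^2$. A sum over $i$ runs over both kinds of index. All $v_i$ are unit vectors and all $\pi_i$ are nonnegative.

\begin{lemma}\label{lem:id}
$\sum_i\pi_iv_iv_i^\top=I$. Moreover,
\[
\frac{\epsilon}{\sqrt{n+1}}\,I\preceq S^*\preceq\frac1{\sqrt d}\,I .
\]
\end{lemma}

\begin{proof}
Let $H=(w/\mu)\sum_t\omega_tg_tg_t^\top/s_t$. On symmetric matrices, the gradient of $|Sg_t|$ at $S^*$ is $(S^*g_tg_t^\top+g_tg_t^\top S^*)/(2s_t)$. The vanishing of the subgradient in $S$ therefore reads
\[
\tfrac12(S^*H+HS^*)+dS^*-(S^*)^{-1}=0 .
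\]
So $N=H+dI-(S^*)^{-2}$ satisfies $S^*N+NS^*=0$. In an eigenbasis of $S^*$ this says $(\sigma_k+\sigma_l)N_{kl}=0$. Hence $N=0$, that is,
\begin{equation}\label{eq:prec}
(S^*)^{-2}=H+dI .
\end{equation}
Multiplying by $S^*$ on both sides gives the identity. The upper bound on $S^*$ follows from $H\succeq0$.

By Lemma \ref{lem:psi}b, $\omega_t>0$ implies $s_t\ge\epsilon$. Since $\omega_t\le1/2$ and $w/\mu=w^2/(192\epsilon)\le1/\epsilon$, it follows that $H\preceq n\epsilon^{-2}I$. Also $d\le\epsilon^{-2}$, so (\ref{eq:prec}) gives the lower bound.
\end{proof}

The next lemma is the main estimate. Part a gives the cost of moving the mean, whatever happens to the covariance. Part b gives the cost of shrinking the covariance, whatever happens to the mean.

\begin{lemma}\label{lem:gap}
Let $x\in\R^d$ and $S\in\mathcal P$.

a) For every $p\in\R^d$ with $|p|\le1/4$,
\[
B(x,S)\ge\ip{p}{(S^*)^{-1}(x-x^*)}-2|p|^2 .
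\]
In particular $B(x,S)\ge0$.

b) If $|Sg|\le\frac34|S^*g|$ for some $g\ne0$, then $B(x,S)\ge1/32$.
\end{lemma}

\begin{proof}
Put $z=(S^*)^{-1}(x-x^*)$, $M=S(S^*)^{-1}$, $P=(M^\top M)^{1/2}$ and $\rho_i=|Mv_i|$. Then $\det M=\det P$ and
\begin{equation}\label{eq:rho}
\rho_i=|Pv_i|\ge v_i^\top Pv_i>0 .
\end{equation}
Let $\lambda_i=\ip{p}{v_i}$, so that $|\lambda_i|\le1/4$.

For a round $t$ one has $|Sg_t|=s_t\rho_t$ and $m_t(x)-m_t(x^*)=s_t\ip{v_t}{z}$. Apply Lemma \ref{lem:psi}c with $\lambda=\lambda_t$ and $r'=s_t\rho_t-\epsilon\le s_t\rho_t$. The contribution of round $t$ to $B$ is then at least
\begin{equation}\label{eq:data}
\pi_t\left[(\rho_t-1)+\lambda_t\ip{v_t}{z}-\lambda_t\alpha_t(\rho_t-1)-\frac{\lambda_t^2}{4}\rho_t\right].
\end{equation}
For the prior indices,
\[
d|x-x^*|^2=\sum_k\pi_k\ip{v_k}{z}^2,\qquad
d\tr S^2=\sum_k\pi_k\rho_k^2,\qquad
d\tr (S^*)^2=\sum_k\pi_k .
\]
The contribution of the divergence to $B$ is therefore
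\begin{align}
&\sum_k\pi_k\left[\frac{\rho_k^2-1}{2}+\frac{\ip{v_k}{z}^2}{2}\right]-\log\det P\notag\\
&\qquad\ge\sum_k\pi_k\left[(\rho_k-1)+\lambda_k\ip{v_k}{z}-\frac{\lambda_k^2}{2}\right]-\log\det P.\label{eq:prior}
\end{align}
Write $\kappa(\rho)=\rho-1-\log\rho\ge0$.

\emph{Part a.} By Lemma \ref{lem:id}, Jensen's inequality in an eigenbasis of $P$, and (\ref{eq:rho}),
\[
\log\det P=\sum_i\pi_i\,v_i^\top(\log P)v_i\le\sum_i\pi_i\log(v_i^\top Pv_i)\le\sum_i\pi_i\log\rho_i .
\]
Set $b_t=\lambda_t\alpha_t+\lambda_t^2/4$. Adding (\ref{eq:data}) over $t$ to (\ref{eq:prior}) gives
\begin{align*}
B(x,S)\ge\sum_i\pi_i\lambda_i\ip{v_i}{z}
&+\sum_t\pi_t\left[\kappa(\rho_t)-b_t(\rho_t-1)-\frac{\lambda_t^2}{4}\right]\\
&+\sum_k\pi_k\left[\kappa(\rho_k)-\frac{\lambda_k^2}{2}\right].
\end{align*}
For $|b|\le1/2$, minimizing over $\rho>0$ shows that
\[
\kappa(\rho)-b(\rho-1)\ge b+\log(1-b)\ge-b^2 .
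\]
Since $|b_t|\le\frac{17}{16}|\lambda_t|\le\frac12$, the bracket with index $i$ is at least $-2\lambda_i^2$ in both sums. Lemma \ref{lem:id} gives $\sum_i\pi_i\lambda_i\ip{v_i}{z}=\ip{p}{z}$ and $\sum_i\pi_i\lambda_i^2=|p|^2$. This proves a.

\emph{Part b.} Take $p=0$ in (\ref{eq:data}) and (\ref{eq:prior}). Lemma \ref{lem:id} and (\ref{eq:rho}) give $\sum_i\pi_i=d$ and $\sum_i\pi_i\rho_i\ge\tr P$. Hence
\[
B(x,S)\ge\tr P-d-\log\det P ,
\]
which is the sum of $\kappa$ over the eigenvalues of $P$. Because $|PS^*g|=|Sg|\le\frac34|S^*g|$, the smallest eigenvalue of $P$ is at most $3/4$. The function $\kappa$ decreases on $(0,1]$, and $\kappa(3/4)=\log(4/3)-1/4>1/32$.
\end{proof}

The two parts are now applied at adjacent resolutions.

\begin{lemma}\label{lem:mono}
For every $n\ge0$, $\Psi_{n+1}\ge\Psi_n-2(n+1)^{-2}$.
\end{lemma}

\begin{proof}
Since $\mu_0d\ge1$, the function $L_n-|x|^2/2$ is convex. Consequently $L_n\ge\Psi_n+|x-x^*|^2/2$ on the feasible set, and (\ref{eq:acc}) implies
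\[
|x_{n+1}-x^*|\le(n+1)^{-2}.
\]

Write $g=g_{n+1}$ and take any feasible point of $L_{n+1}$. Resolutions beyond $J_n$ contribute nonnegative amounts. By (\ref{eq:gap}) and Lemma \ref{lem:psi}a,
\begin{equation}\label{eq:step}
L_{n+1}\ge\Psi_n-(n+1)^{-2}+\ip{g}{x-x^*}+\sum_{j\le J_n}A_j,
\end{equation}
where
\[
A_j=\mu_jB_j(x,S_j)+\frac{w_j}{2}\max(|S_jg|-\epsilon_j,\,0)\ \ge0 .
\]
Call $j$ \emph{narrow} if $|S_j^*g|<2\epsilon_j$ and \emph{wide} otherwise. Resolution 0 is narrow, because $S_0^*\preceq\epsilon_0I$ by Lemma \ref{lem:id}.

Suppose $j$ is narrow. The vector $p=-S_j^*g/\mu_j$ has $|p|\le2\epsilon_j/\mu_j=w_j/96\le1/4$. Lemma \ref{lem:gap}a gives
\begin{equation}\label{eq:narrow}
\ip{g}{x-x^*}+A_j\ge-\frac{2|S_j^*g|^2}{\mu_j}\ge-\frac{w_j\epsilon_j}{24}.
\end{equation}

Suppose $j$ is wide. If $|S_jg|\ge\frac32\epsilon_j$, the second term of $A_j$ is at least $w_j\epsilon_j/4$. Otherwise $|S_jg|\le\frac34|S_j^*g|$, and Lemma \ref{lem:gap}b shows that the first term is at least $\mu_j/32=6\epsilon_j/w_j$. In both cases
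\begin{equation}\label{eq:wide}
A_j\ge\frac{w_j\epsilon_j}{4}.
\end{equation}

If some resolution is wide, let $j\ge1$ be the first one. Then $j-1$ is narrow and
\[
w_{j-1}\epsilon_{j-1}=\frac{2(j+2)}{j}\,w_j\epsilon_j\le6w_j\epsilon_j .
\]
By (\ref{eq:narrow}) and (\ref{eq:wide}), $\ip{g}{x-x^*}+A_{j-1}+A_j\ge0$.

If no resolution is wide, (\ref{eq:narrow}) at $j=J_n$ gives
\[
\ip{g}{x-x^*}+A_{J_n}\ge-\epsilon_{J_n}\ge-(n+1)^{-2}.
\]
In either case (\ref{eq:step}) yields the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Since $\Psi_0\ge0$, Lemma \ref{lem:mono} gives $\Psi_T\ge-\pi^2/3>-4$.

Evaluate $L_T$ at $x=\theta$ and $S_j=\epsilon_jI$. Assumption \ref{ass:grad} gives $|S_jg_t|-\epsilon_j\le0$, so each $\psi$ term equals $|m_t(\theta)|$. Since $|\theta|\le1$,
\[
D(\theta,\epsilon_jI)=\frac d2\left(|\theta|^2+4^{-j}-1\right)+dj\log2\le d\left(j+\tfrac12\right).
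\]
The identities $\sum_{j\ge0}2^{-j}(j+1)(j+2)=16$ and $\sum_{j\ge0}2^{-j}j(j+1)(j+2)=48$ then give
\[
\sum_j\mu_jD(\theta,\epsilon_jI)\le\frac{192\sqrt d}{\tau}(48+8)=\frac{10752\sqrt d}{\tau}.
\]
Because $\sum_jw_j\le\tau$,
\[
-4\le\Psi_T\le\sum_{t\le T}m_t(\theta)+\tau\sum_{t\le T}|m_t(\theta)|+\frac{10752\sqrt d}{\tau}.
\]
Substituting $m_t(\theta)=-\ip{g_t}{x_t-\theta}$ completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:time}]
By Lemma \ref{lem:id}, the minimum of $L_n$ is attained in
\[
Q=\Theta\times\prod_{j\le J_n}\left\{S=S^\top:\ \frac{\epsilon_j}{n+2}I\preceq S\preceq\frac1{\sqrt d}I\right\}.
\]
Use the Frobenius norm on matrices. The set $Q$ lies in the ball of radius $\sqrt{J_n+2}$ about the origin and contains a ball of radius $\min(r_0,1/(4\sqrt d))$. The matrix constraints can be separated by symmetric Gaussian elimination.

Since $\epsilon_{J_n}\ge1/(2\sqrt d(n+1)^2)$, the quantity $|L_n|$ is bounded on $Q$ by $1/\tau$ times a polynomial in $d$ and $n$. Values and subgradients are explicit from (\ref{eq:psi})--(\ref{eq:L}). The ellipsoid method with $\eta=\frac12(n+1)^{-4}$ gives the result.
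\end{proof}

\section{Proof of Theorem \ref{thm:upper}}\label{app:upper}

Put $\ell_t=a_t(y_t-\ip{u_t}{\theta})=R\ip{g_t}{x_t-\theta/R}$. Then $\ell_t=e_t$ for a truthful answer and $\ell_t=-e_t$ for a false one. Theorem \ref{thm:main} gives, for every realized sequence,
\begin{equation}\label{eq:path}
\sum_{t\le T}\ell_t\le\tau\Reg_T+\frac{c_0R\sqrt d}{\tau}.
\end{equation}

a) The left side of (\ref{eq:path}) equals $\Reg_T-2\Lambda_T$, which gives the first claim. If $R=1$ then $e_t\le2$, so $\Lambda_T\le2C$.

b) Given the past, the context and the guess, the conditional expectation of $\ell_t$ is at least $2\gamma e_t$. Taking expectations in (\ref{eq:path}) with $\tau=\gamma$ gives $\gamma E[\Reg_T]\le c_0R\sqrt d/\gamma$.

c) Apply the linear map from John's theorem to $\Theta$ and its inverse transpose to the contexts. Inner products are unchanged. Now $\Theta$ contains the Euclidean unit ball, so $|u_t|\le1$, and one may take $R=\sqrt d$. Both $Rx_t$ and $\theta$ lie in $\Theta$, and $u_t$ lies in its polar. Thus $e_t\le2$ and $\Lambda_T\le2C$. The claim follows from the first bound in part a. \qed

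\section{Proof of Theorem \ref{thm:lower}}\label{app:lower}

Let $f_1,\dots,f_d$ be the coordinate vectors. Each construction can be extended to a longer horizon by adding truthful rounds.

\emph{The dimension terms in a and d.} Let the coordinates of $\theta$ be independent and uniform on $\{-h,h\}$, where $h=1/\sqrt d$ for the ball and $h=1$ for the cube. Present $f_1,\dots,f_d$ in order and answer truthfully. The guess $y_i$ is independent of $\theta_i$, so $E|y_i-\theta_i|\ge h$. Some fixed $\theta$ therefore has expected regret at least $dh$.

\emph{The corruption terms, and b.} Present $f_1$ in every round. Answer $+1$ if $y_t\ge0$ and $-1$ otherwise. The transcript does not depend on $\theta$. Compare $\theta=f_1$ with $\theta=-f_1$, marking the corresponding quantities with superscripts $\pm$. In every round the two errors add up to at least 2. The answer is false for at most one of the two vectors, and the error for that vector is then at most 1. Hence
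\[
\Reg_T^++\Reg_T^-\ge2T,\qquad\Lambda_T^++\Lambda_T^-\le T .
\]
Running this adversary for $C$ rounds uses at most $C$ false answers and forces expected regret at least $C$ for one of the two vectors. This completes a and d. Under the hypothesis of b, the display gives $2T\le AT+2B$ for all $T$, so $A\ge2$.

\emph{Part c.} Draw $\theta$ as above with $h=1/\sqrt d$. Present each $f_i$ for $N=\lceil1/(32\gamma^2)\rceil$ consecutive rounds. Fix a round with context $f_i$, and condition on the other coordinates of $\theta$ and on the learner's internal randomness. Let $P_+$ and $P_-$ be the laws of the earlier answers under $\theta_i=h$ and $\theta_i=-h$.

If $N=1$ these laws coincide. Otherwise $\gamma\le1/4$. At most $N-1$ earlier rounds have context $f_i$, and by the chain rule each adds at most
\[
2\gamma\log\frac{1+2\gamma}{1-2\gamma}\le16\gamma^2
\]
to the divergence between $P_+$ and $P_-$. The other rounds add nothing. The divergence is therefore at most $1/2$, and Pinsker's inequality bounds the total variation distance by $1/2$.

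Since $|y-h|+|y+h|\ge2h$ for every $y$, the expected error in this round is at least $h/2$. Summing over the $dN$ rounds gives expected regret at least $\sqrt d/(64\gamma^2)$. Some fixed $\theta$ attains this bound. \qed

\end{document}
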